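# Coexistence curve of the three-dimensional lattice mixture near its consolute point bounded by a random-current method

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the coexistence curve of the standard model of a binary liquid, the nearest-neighbour Ising mixture on the cubic lattice. Fameli and Balzarini measured an apparent exponent $\beta=0.367\pm0.006$ for *n*-heptane+nitrobenzene, against a calculated value near $0.326$. Both numbers lie below the classical value $1/2$, but the best upper bound proved for the model has been $\beta\le1/2$. We prove that the order parameter satisfies $\Delta\phi\ge c\,t^{1/2-\varepsilon}$ for some $\varepsilon>0$, so that $\beta<1/2$ strictly. The proof uses recent estimates at the critical point and assumes neither scaling nor the existence of exponents. We do not obtain a useful numerical value of $\varepsilon$.

## 1 Introduction

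Below its consolute temperature a binary liquid separates into two phases. Their compositions are expected to differ by $\Delta\phi\simeq B_0t^\beta$, where $t$ measures the distance from the critical point. Classical theories give a parabolic coexistence curve, $\beta=1/2$.

Fameli and Balzarini [1] found an apparent exponent of $0.367$ by optical interferometry. They compared it with the field-theoretical estimate $0.326$ [2], and left open the possibility that the asymptotic region lies closer to the critical point than their data. No fit over a finite range can settle what happens in that limit. Here we treat the limit directly for the lattice mixture.

The numerical conformal bootstrap gives $\beta\approx0.3264$ [3], and wider certified bounds have been obtained by the same method [4]. These results assume a conformally invariant scaling limit. For the lattice model itself much less is known. Aizenman, Barsky and Fernández [5] proved in 1987 that
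$$\Delta\phi\ge c\,t^{1/2},$$
and a short proof was later given in [6]. This bound is sharp above four dimensions [7]. In three dimensions the transition is continuous [8], and recent work gives power-law upper bounds on the critical isotherm [9] and scaling relations at the critical temperature [10]. None of these results excludes a parabolic curve, and we know of no earlier improvement of the exponent $1/2$.

We obtain such an improvement. The derivative of $\Delta\phi^2$ can be written as a sum over clusters of random currents. The classical argument loses a factor in each term: the ratio of the magnetization next to a cluster, once the cluster is deleted, to the bulk magnetization. It bounds this ratio by one. We show that it is polynomially small for all but a negligible set of clusters.

## 2 Features of the method

### 2.1 Observation of the mixture with random currents

The two species are the spins $\sigma_a=\pm1$, $a\in\mathbb Z^3$, with coupling $J$ in units of $k_BT$. We put $t=J-J_c$, which is asymptotically proportional to the reduced temperature. The difference $\Delta\phi(t)$ in volume fraction equals the spontaneous magnetization.

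Let $\mu$ be the critical state and $G$ its two-point function. Put $g(r)=G(0,re_1)$. Let $\Lambda_r(a)$ be the cube of radius $r$ about $a$, with $\Lambda_r=\Lambda_r(0)$, and let $\pi(r)$ be the critical magnetization at the centre of $\Lambda_r$ with plus boundary. Distances use the maximum norm, and integer parts are omitted. The signs $\lesssim$ and $\asymp$ hide constants independent of all lengths.

We take three estimates from the literature.

* **(A)** $\sum_{a\in\Lambda_R}G(0,a)^2\lesssim R^3g(R)^2$. This is due to Huang; see also Chang, Liu, Ma and Xu. It is quoted as (UB) in [10].
* **(B)** $\pi(R)\lesssim\sqrt{g(R)}$ [10, Proposition 1.3].
* **(C)** A plus boundary on $\Lambda_{4R}$ increases the $\mu$-probability of any event in $\Lambda_R$ by at most a constant factor [10, Proposition 3.1 and Section 1.2].

We also use the Griffiths, GHS and FKG inequalities, and the Fortuin–Kasteleyn (FK) representation. By (A), the Messager–Miracle-Solé (MMS) inequalities [11] and the sliding-scale infrared bound [12, Theorem 5.6],
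$$G(0,a)\asymp g(|a|),\qquad (r/R)^{3/2}\lesssim g(R)/g(r)\lesssim r/R\quad(r\le R).\tag{1}$$
The sums of $G(0,\cdot)$ over a cube and over a square of radius $r$ are therefore of order $r^3g(r)$ and $r^2g(r)$.

A *network* $H$ is a finite graph with nonnegative couplings, and $G_H$ is its two-point function. A positive field is represented by edges to a vertex $*$ whose spin is $+$. We say that $H$ is *critical in* a cube if it coincides there with the zero-field lattice at $J_c$.

For a vertex set $T$, the network $H\setminus T$ has $T$ deleted, and $H/T$ has $T$ wired into a single spin. We write $G_H(a,T)$ for the correlation with that spin. Correlations with deleted vertices are zero. The Griffiths and GHS inequalities give
$$G_H(a,b)\le G_{H/T}(a,b)\le G_{H\setminus T}(a,b)+G_H(a,T)G_H(b,T).\tag{2}$$
Apply this to the exterior of a cube and use (B). For a large absolute constant $M$,
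$$H\text{ critical in }\Lambda_{Mr}\quad\Longrightarrow\quad G_H(a,b)\asymp G(a,b)\quad(a,b\in\Lambda_r).\tag{3}$$

Let $W^{A,B}$ be the weight of two independent random currents with sources $A$ and $B$, divided by the square of the sourceless partition function. Connections and clusters refer to the sum of the currents. Let $W^{ab}(K)$ be the $W^{ab,\emptyset}$-weight of the event that the cluster of $a$ has vertex set $K$. Given a cluster $K$, the remaining currents live on $H\setminus K$. The switching lemma (see [8,12]) gives
$$\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle=W^{abuv,\emptyset}[a\nleftrightarrow b]=\sum_KW^{bv}(K)\,G_{H\setminus K}(a,u)+(u\text{ and }v\text{ exchanged}).\tag{4}$$

We shall need two further facts. The first is that **wiring $T$ cannot increase the weight of given clusters that avoid $T$ and contain all the sources**. That weight is a local factor times $\langle\exp\sum J_{uv}\sigma_u\sigma_v\rangle^{-2}$. Here the sum runs over the edges meeting the clusters, and the expectation is taken without those edges. The claim follows from Griffiths' inequality.

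The second fact is that, for $\chi_U=\max_{a\in U}\sum_{a'\in U}G_H(a,a')$,
$$2\chi_U\,G_H(y,x)\ge\min_{a\in U}G_H(y,a)\sum_{a\in U}G_H(a,x).\tag{5}$$
Indeed, with sources $y,x$ in the first current, the cluster contains $a$ with probability $G_H(y,a)G_H(a,x)/G_H(y,x)$. It contains both $a$ and $a'$ with probability at most
$$G_H(y,a)G_H(a,a')G_H(a',x)/G_H(y,x)$$
plus the term with $a,a'$ exchanged. This is [12, Proposition A.3], whose proof holds on any network. Now apply $(\mathbb EN)^2\le\mathbb EN^2$ to $N=\sum_{a\in U}\mathbf 1[a\leftrightarrow y]/G_H(y,a)$.

### 2.2 Preparation of the critical estimates

The first lemma is a linear form of the compensating-field method of [10], where couplings are changed at fixed spin means. A related construction is credited there to Chang, Liu, Ma and Xu. We claim no priority for the regularity statements of this subsection, but prove them in the form needed.

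**Lemma 1.** *Suppose that $\Sigma$ separates $y$ from $x$ in $H$, and that $\nu\ge0$ satisfies $G_H\nu\ge1$ on $\Sigma$. Put $U=\max_\Sigma G_H(y,\cdot)$ and $V=\max_\Sigma G_H(x,\cdot)$. Then*
$$G_H(y,x)\le2UV\,\nu^{\mathsf T}G_H\nu .$$

*Proof.* An arbitrary signed field can only decrease a spin covariance from its zero-field value [13, Corollary 1.3]. Expand this inequality to second order in a field $f$. With $m=G_Hf$ it gives $\partial_{J_{uv}}(f^{\mathsf T}G_Hf)\le2m_um_v$. At fixed $m$, removing edges with $m_um_v\le0$ therefore cannot increase $m^{\mathsf T}G_H^{-1}m$.

Take $f=\alpha\delta_y+\alpha'\delta_x-2\nu$ with $\alpha=1/U$ and $\alpha'=1/V$. Then $m\le0$ on $\Sigma$. Remove all edges leaving $\{m>0\}$. If $m_y$ and $m_x$ are both positive, $y$ and $x$ now lie in different components. Since $\sigma^2=1$, in every case
$$f^{\mathsf T}G_Hf\ge(m_y)_+^2+(m_x)_+^2\ge2\alpha m_y+2\alpha'm_x-\alpha^2-\alpha'^2.$$
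Expanding both sides gives $2\alpha\alpha'G_H(y,x)\le4\nu^{\mathsf T}G_H\nu$. ∎

Let $\lambda(r,R)$ be the critical correlation between the wired cube $\Lambda_r$ and the wired exterior of $\Lambda_R$. Let $Z(\eta,\xi)$ be the partition function of the annulus between them, possibly in a field, with inner and outer spins $\eta$ and $\xi$. The FKG lattice condition gives
$$Z(\eta,\xi)=a(\eta)b(\xi)e^{I(\eta,\xi)},\qquad 0\le I\le I_0:=\log\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}.\tag{6}$$
Two outer conditions thus produce inner laws whose ratio is at most $e^{2I_0}$ and whose total variation distance is at most $I_0$. In zero field, $e^{I_0}=[(1+\lambda)/(1-\lambda)]^2$.

**Lemma 2.** *After enlarging $M$, the following holds. If $H$ is critical in $\Lambda_{Mr}$ and $x$ lies outside this cube, then $q=G_H(\cdot,x)$ satisfies*
$$q(a)\asymp q(0)\quad(a\in\Lambda_r),\qquad G_H(\Lambda_r,x)\lesssim q(0)/\sqrt{g(r)}.$$
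*Moreover, $\lambda(r,R)\lesssim\sqrt{r/R}$.*

*Proof.* Put $B=\Lambda_r$. For $j\le n$, let $\bar\sigma_j$ be the average spin on $\Lambda_{2r_j}\setminus\Lambda_{r_j}$, where $r_j=2^{j+3}r$. By (1), $Y=\sum_j\bar\sigma_j/\sqrt{g(r_j)}$ has variance $O(n)$.

By (C) and Bayes' formula, conditioning $B$ to be plus increases probabilities outside $\Lambda_{4r}$ by a bounded factor. The conditional mean of $Y$ is therefore $O(\sqrt n)$. Hence on some shell the average of $G(B,\cdot)$ is $O(\sqrt{g(r_j)/n})$. The MMS inequalities hold also with a pinned central cube [11]. They extend this bound to every point of $\Sigma=\{|z|=\rho\}$, where $\rho=6r_j$. By GHS,
$$U:=\max_\Sigma G_H(B,\cdot)\lesssim\sqrt{g(\rho)/n}+\pi(Mr/2).$$

Apply Lemma 1 in $H/B$, with $\nu$ a constant of order $1/(\rho^3g(\rho))$ on $\Lambda_{2\rho}\setminus\Lambda_\rho$. Using (2) and (3), we get
$$G_H(B,x)\le C\,U\Big(\max_\Sigma q+U\,G_H(B,x)\Big)\big/g(\rho).$$
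Choose $n$, and then $M$, so that $CU^2\le g(\rho)/2$. This proves
$$G_H(\Lambda_r,x)\lesssim\max_{\Lambda_{Cr}}q\big/\sqrt{g(r)}.\tag{7}$$
Taking for $x$ the wired exterior of $\Lambda_R$ gives the bound on $\lambda$. By (6), all boundary conditions outside $\Lambda_{Cr}$ now give laws on $\Lambda_r$ comparable to $\mu$.

It remains to compare the values of $q$. Let $|e|\le\epsilon r$. MMS monotonicity gives
$$\sum_{z\in\Lambda_r}|G(0,z)-G(0,z+e)|\lesssim\epsilon r^3g(r).$$
For any choice of signs, $\sum_{a\in\Lambda_{r/2}}\pm(\sigma_a-\sigma_{a+e})$ therefore has variance $O(\epsilon r^6g(r))$. Comparability of the laws then shows that, for every condition $\xi$ outside $\Lambda_{Cr}$, the average over $a$ of $|\mu^\xi(\sigma_a-\sigma_{a+e})|$ is $O(\sqrt{\epsilon g(r)})$.

By translation invariance and Jensen's inequality, the conditional expectation of $\sigma_0-\sigma_e$ given the exterior of $\Lambda_{2Cr}$ has $L^1(\mu)$-norm $O(\sqrt{\epsilon g(r)})$. Using comparability once more, the same bound holds uniformly in the condition outside a larger cube $\Lambda_{C'r}$.

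In the FK representation, $\sigma_x$ is correlated with a function on a set only when $x$ is connected to that set. With (7) we obtain
$$|q(0)-q(e)|\lesssim\sqrt{\epsilon g(r)}\,G_H(\Lambda_{C'r+1},x)\lesssim\sqrt\epsilon\,\max_{\Lambda_{C''r}}q.$$

Let $d(a)$ be the distance to the complement of $\Lambda_{2R}$, and put $\Phi=\max_ad(a)^3q(a)$. Apply the last estimate at the maximizer, on a scale that is a small multiple of $d(a)$, and average over $e$. This gives $\Phi\le C_\epsilon\sum_{\Lambda_{2R}}q+C\sqrt\epsilon\,\Phi$; when $d(a)$ is bounded, this inequality is trivial. For small $\epsilon$, the maximum of $q$ on $\Lambda_R$ is thus bounded by a constant times its average on $\Lambda_{2R}$. By (3) and (5), that average is $O(\min_{\Lambda_R}q)$. Together with (7), this completes the proof. ∎

**Lemma 3.** *There is $\kappa>0$ such that $g(R)/g(r)\lesssim(r/R)^{1+\kappa}$ for $r\le R$.*

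*Proof.* Write $\tau_x$ for translation and put $\nabla=1-\tau_{se_1}$. Let $F,F'$ be supported in $\Lambda_{5s}$ and bounded by one. We claim that
$$|\nabla^6\mu(F\tau_xF')|\lesssim(s/|x|)^3\qquad(|x_1|\le6s,\ |x|\ge Cs).\tag{8}$$
Suppose, by symmetry, that $x_2=|x|$. For $e=e_2$ and for $e=e_1+e_2$, reflection positivity in planes orthogonal to $e$ represents $\tau_e$ as a positive self-adjoint contraction. Three differences of step $se$ therefore cost at most
$$\sup_{0\le\zeta\le1}(1-\zeta^s)^3\zeta^{c|x|}\lesssim(s/|x|)^3.$$
Since $\nabla=\tau_{-se_2}[(1-\tau_{s(e_1+e_2)})-(1-\tau_{se_2})]$, every term of $\nabla^6$ contains three differences of one kind. This proves (8).

In applying (8) to a spin, we replace the spin by its conditional expectation given the exterior of a cube of radius $s$. This is bounded by $\pi(s)$.

For local functions on the plane $x_1=0$, define
$$\mathcal B_s(F,F')=\sum_{x:\,x_1=0}\nabla^6\mu(F\tau_xF').$$
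This form is positive semidefinite. Indeed, it is the limit per unit area of the form $(1-T^s)^6$, where $T$ is the transfer operator, evaluated on sums of translates over large squares.

Let $\varrho$ be the spectral measure, per unit area, of the total spin of such a square. The centred sixth difference of $G$ corresponds to the multiplier
$$20-30\zeta^s+12\zeta^{2s}-2\zeta^{3s}\ge12(1-\zeta^s).$$
Hence (1) and (8) give $\int(1-\zeta^s)\,d\varrho\lesssim s^2g(s)$, uniformly in the square. We also have $\sum_{j\ge0}2^{-j}(1-y^{2^j})^6\lesssim1-y$ for $y\in[0,1]$. Fatou's lemma now yields
$$\sum_{j\ge0}2^{-j}\mathcal B_{2^js}(\sigma_0,\sigma_0)\lesssim s^2g(s).\tag{9}$$

For a lower bound, put the field $h=1/(\ell^2\sqrt{g(\ell)})$ on the square of radius $s$ in the plane. Here $s/\ell$ is a large fixed number. Let $X$ be the field energy, and set $F=e^X/\mu(e^X)$ and $m(z)=\mu(F\sigma_z)$.

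On a subsquare of side $\ell$ the field energy has variance of order one. By convexity of the logarithmic moment generating function, the field on that subsquare alone induces a total magnetization $\gtrsim1/h$ on it. By Griffiths' inequality, the sum of $m$ over the whole square is then $\gtrsim s^2\sqrt{g(\ell)}$.

At distance at least $s$ from the plane, $0\le m\lesssim\sqrt{g(s)}$. By (C), the conditional expectation of $F$ given the exterior of $\Lambda_{4s}$ is bounded independently of $\ell$. Thus (8) gives
$$\mathcal B_s(F,\sigma_0)\ge cs^2\sqrt{g(\ell)}-Cs^2\sqrt{g(s)}\ge s^2\sqrt{g(s)},$$
where the last step uses (1) and the choice of $s/\ell$.

GHS gives $\mu(F^2)\le e^{2\operatorname{Var}X}\lesssim1$, so $\mathcal B_s(F,F)\lesssim s^2$. By the Cauchy–Schwarz inequality, $\mathcal B_s(\sigma_0,\sigma_0)\gtrsim s^2g(s)$ for large $s$.

With $z_j=2^jg(2^j)$, inequality (9) now reads $\sum_{j\ge k}z_j\lesssim z_k$. This forces geometric decay of the ratios $z_j/z_k$ in $j-k$. ∎

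### 2.3 Control of correlations by a field

Fix $Q\ge4$ such that $\lambda(r,Qr/4)\le1/4$ for all $r$, and define the shell $S_\rho=\Lambda_{Q^2\rho}\setminus\Lambda_{Q\rho}$.

**Lemma 4.** *For every $\delta>0$ and all large $\rho$, there is a field $h\le C_\delta/(\rho^3\sqrt{g(\rho)})$ on $S_\rho$ for which the annulus $\Lambda_{Q^3\rho}\setminus\Lambda_\rho$ has $I_0\le\delta$.*

*Proof.* We first show that sparse sets carry little correlation. For $\Omega\subset S_\rho$, delete $S_\rho\setminus\Omega$ and wire each side of the shell. Let $p(\Omega)$ be the FK crossing probability. We claim that
$$p(\Omega)\lesssim|\Omega|/\rho^3.\tag{10}$$

Couple all translates of this model by vectors $w\in\Lambda_{Q\rho}$. To do so, use stationary monotone heat-bath dynamics with common independent randomness on each edge. Let $Y$ be the fraction of translates that are crossed. Every translate is dominated by the wired model on $\Lambda_{(Q^2-Q)\rho}\setminus\Lambda_{2Q\rho}$. Hence $\mathbb P(Y=0)\ge1/2$, and $\operatorname{Var}Y\ge p(\Omega)^2/2$.

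The randomness of any one edge is used by a fraction $O(|\Omega|/\rho^3)$ of the translates. Apply the Cauchy–Schwarz inequality to each term of the orthogonal Hoeffding–Efron–Stein decomposition [14]. It gives $\operatorname{Var}Y\lesssim p(\Omega)|\Omega|/\rho^3$, which proves (10).

Now wire $\Lambda_\rho$ to a vertex $y$ and the exterior of $\Lambda_{Q^3\rho}$ to a vertex $x$. Whatever the field on $S_\rho$, their magnetizations are at most $1/4$. It therefore suffices to make their covariance small.

Let $\mathcal S$ be the network left after deleting the cluster of $*$ in a sourceless double current. By switching, $\langle\sigma_y;\sigma_z\rangle_h=\mathbb E\,G_{\mathcal S}(y,z)$. Tile $S_\rho$ by cubes $b$ of side comparable to $s\ll\rho$, and take $h=\epsilon/(s^3\sqrt{g(s)})$. Call $b$ *clean* if the cluster of $*$ avoids its $2M$-fold enlargement.

By GHS, each magnetization near $b$ is at most $\pi(s)+Chs^3g(s)\lesssim\sqrt{g(s)}$. By Jensen's inequality, the probability that a field edge within distance $ns$ of $b$ carries current is then $O(\epsilon n^3)$. Suppose that no such edge does. Wiring the enlargement of $b$ shows that it is connected to $*$ with probability at most $\lambda(Cs,ns)^2\lesssim1/n$. The union $\Omega$ of the unclean cubes thus has expected density $O(\epsilon n^3+1/n)$.

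Delete the clean cubes one at a time. By (2) and Lemma 2,
$$G_{\mathcal S}(y,x)\le p(\Omega)+\sum_{b\text{ clean}}G_{\mathcal S}(y,b)G_{\mathcal S}(b,x)\le p(\Omega)+\frac{C\sqrt{s/\rho}}{s^3\sqrt{g(s)}}\sum_{z\in S_\rho}G_{\mathcal S}(y,z).$$
GHS concavity gives $h\sum_{z\in S_\rho}\langle\sigma_y;\sigma_z\rangle_h\le1$. Taking expectations,
$$\langle\sigma_y;\sigma_x\rangle_h\lesssim\epsilon n^3+1/n+\epsilon^{-1}\sqrt{s/\rho}.$$
Choose $n$, then $\epsilon$, and then $s/\rho$. ∎

## 3 Results

### 3.1 The critical exponent β

**Theorem.** *There are $c,\varepsilon>0$ such that, for all sufficiently small $t>0$,*
$$\Delta\phi(t)\ge c\,t^{1/2-\varepsilon}.$$
*In particular, $\limsup_{t\downarrow0}\log\Delta\phi(t)/\log t<1/2$.*

The gain over the classical bound comes from the following estimate, proved in Section 3.2.

**Proposition.** *For every $p$ there is $\alpha\in(0,1]$ such that the following holds for all large $L$. Let $H$ be critical in $\Lambda_L$, let $o$ and $*$ lie outside $\Lambda_L$, and let $u$ be a neighbour of $0$. Then*
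$$\sum_{K\not\ni*}W^{ou}(K)\,\mathbf 1\big[G_{H\setminus K}(0,*)>L^{-\alpha}G_H(0,*)\big]\le L^{-p}.$$

*Proof of the Theorem.* Put $L=t^{-1/8}$ and $h=t^5$. Work on a large torus, with field $h$ and coupling $J\in[J_c,J_c+t]$. Let $m$ be the magnetization and put $m_K(v)=G_{H\setminus K}(v,*)\le m$. By (4),
$$\partial_Jm=\sum_{(u,v)}\sum_{K\not\ni*}W^{0u}(K)\,m_K(v),\tag{11}$$
where $(u,v)$ runs over oriented lattice edges.

For $J\ge J_c$, every finite set $S\ni0$ satisfies [6]
$$J\sum_{u\in S,\ v\notin S,\ u\sim v}G_S(0,u)\ge1.$$
Take for $S$ the part of $\Lambda_R$ not connected to $*$ in a sourceless double current, and average. The origin belongs to $S$ with probability $1-m^2$.

Since $\sum_u\langle\sigma_0;\sigma_u\rangle\le1/h$, we can choose $R\le C/h$ so that the edges leaving $\Lambda_R$ contribute at most $1/8$. For the other edges, $v$ must be connected to $*$. Given the cluster $K$ of $0$, this has probability $m_K(v)^2$. Thus
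$$\tfrac78-m^2\le J\sum_{(u,v):\,|v|\le R}\ \sum_{K\not\ni*}W^{0u}(K)\,m_K(v)^2.\tag{12}$$

Suppose that $m\le L^{-2}$. The terms with $|v|\le L+1$ then total $O(L^3m^2)=o(1)$.

For any other $v$, reset the couplings in $\Lambda_L(v)$ to $J_c$ and remove the field there. Since $tL^3=o(1)$, cluster weights change by bounded factors. In the FK representation, $m_K(v)$ changes by a bounded factor and an additive error $O(hL^3)$.

Apply the Proposition at $v$, with $p=121$. There are $O(L^{120})$ edges in (12), so the exceptional clusters contribute $o(1)$. All other clusters satisfy $m_K(v)\lesssim L^{-\alpha}(m+t^3)$. Comparing (11) with (12) gives
$$\partial_J(m+t^3)^2\gtrsim L^\alpha\qquad\text{as long as }m\le L^{-2}.$$
Integrate from $J_c$ to $J_c+t/2$ and let the torus grow. With $\varepsilon=\alpha/16$, we obtain
$$m(J,h)\gtrsim t^{1/2-\varepsilon}\qquad(J_c+t/2\le J\le J_c+t).\tag{13}$$

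It remains to remove the field. Let $G^h$ and $G^0$ be the untruncated correlations in the field and in the free zero-field state. The two pressures differ by at most $h$. Integrating their $J$-derivatives, we find a $J$ in the range of (13) at which the nearest-neighbour correlations differ by at most $h/t=t^4$.

For neighbours $y,y'$, Lebowitz's inequality [15] states that
$$|G^h(x,y)G^0(x,y')-G^h(x,y')G^0(x,y)|\le G^h(y,y')-G^0(y,y').$$
Since $G^h\ge m^2$, the ratio $G^0/G^h$ changes by at most $t^4/m^4\lesssim t^2$ per lattice step. It equals one on the diagonal.

Take $k=C/m^2\lesssim1/t$. Then $G^0\ge m^2/2$ on $\Lambda_k\times\Lambda_k$. By the infrared bound [16], the average of $G^0$ over these pairs is at most $\Delta\phi(J-J_c)^2+C'/k$. For large $C$ this gives $\Delta\phi(t)\ge\Delta\phi(J-J_c)\ge m/2$, and (13) finishes the proof. ∎

### 3.2 Depletion by a cluster

We first show that a set of edges which lowers correlations in a shell also lowers the magnetization at its centre.

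**Lemma 5.** *For $c_1,\delta_1>0$ there is $c_2>0$ such that the following holds for all large $\rho$. Let $H$ be critical in $\Lambda_{4MQ^2\rho}$, with $x$ outside this cube. Let $D$ be the decrease in $G_H$ caused by removing a set $A$ of edges. Suppose that a set $P\subset S_\rho$, at distance at least $\delta_1\rho$ from $A$, satisfies*
$$\sum_{a,b\in P}D(a,b)\ge c_1\rho^6g(\rho).$$
*Then $D(0,x)\ge c_2G_H(0,x)$.*

*Proof.* Put $q=G_H(0,x)$. By Lemma 2, $G_H(\cdot,x)\asymp q$ in the region considered.

Let $H_s$, $0\le s\le1$, have the couplings on $A$ multiplied by $s$, and let $G_s$ be its two-point function. For a vertex $b$, define the measure
$$\nu_b=J_{uv}\,W^{bv}_{H_s}(K)\,ds$$
on triples consisting of $s$, an oriented edge $(u,v)$ of $A$, and a set $K$. Write $\Gamma=G_{H_s\setminus K}$ and $f(a)=\Gamma(a,u)$. By (4), $D(a,b)=\int f(a)\,d\nu_b$. We need three inequalities for this measure.

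The first is a differential form of Lebowitz's inequality:
$$\int f(a)\Gamma(a,z)\,d\nu_b\ge G_H(a,z)D(a,b)-2G_H(a,b)D(a,z).\tag{14}$$
For fixed $s$ and a fixed edge, the left side is $J_{uv}W^{zbuv,\emptyset}[a\leftrightarrow z,\ z\nleftrightarrow b]$. The weight of this event is at least $W^{zbuv,\emptyset}[a\leftrightarrow z]-W^{zbuv,\emptyset}[a\leftrightarrow b]$. After switching and summing over edges, the integrand is therefore at least
$$G_s(a,z)\,\partial_sG_s(a,b)-G_s(a,b)\,\partial_sG_s(a,z).$$
Integration, together with monotonicity in $s$, gives (14).

Second, suppose that $G_H(\cdot,z)\le\gamma$ on a set $U$. For every $\theta>0$,
$$\sum_{a\in U}\int f(a)\Gamma(a,z)\,d\nu_b\le\theta\gamma\sum_{a\in U}D(a,b)+\frac{2\chi_U}{\theta}D(z,b).\tag{15}$$
To see this, separate the points with $\Gamma(a,z)\ge\theta\gamma$, and apply (5) to them in $H_s\setminus K$.

Third, for a set $T$ containing neither $a$ nor $b$,
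$$\int f(a)\,\mathbf 1[K\cap T\ne\emptyset]\,d\nu_b\le3\,G_H(a,T)G_H(b,T).\tag{16}$$
In (4), wiring $T$ cannot increase the weight of the configurations in which both source clusters avoid $T$. The integrand in (16) is thus at most $\partial_s(G_{H_s}-G_{H_s/T})(a,b)$, plus the wired weights with $T\leftrightarrow b$ or with $T\leftrightarrow a$. The derivative integrates to at most $G_H(a,T)G_H(b,T)$, by (2). For $T\leftrightarrow b$, condition on the cluster of $a$. The weight is then at most $G_H(b,T)\,\partial_sG_s(a,T)$, which integrates to the same bound. The last term is symmetric. This proves (16).

*Moving one point to $x$.* Combine (14) and (15) with $z=x$ and $U=P$, and sum over $b\in P$. Since $\chi_P\lesssim\rho^3g(\rho)$, we get
$$c_1q\rho^3\lesssim\theta q\rho^3+(1+\theta^{-1})\sum_{a\in P}D(a,x).$$
For small $\theta$ this shows that $\sum_PD(a,x)\gtrsim q\rho^3$. Constants may now depend on $c_1$. Hence, for any $\delta_2\ll\delta_1$, some cube $B$ of radius $\delta_2\rho$ meets $P$ and has $\operatorname{avg}_BD(\cdot,x)\ge c_3q$. The constant $c_3$ does not depend on $\delta_2$.

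*Moving the other point to $0$.* Follow the segment from the centre of $B$ to the origin, starting at distance $4\delta_2\rho$ from that centre. Cover it by a chain of $O(1/\delta_3)$ overlapping cubes of radius $\delta_3\rho$, where $\delta_3\ll\delta_2$. Call the first cube $B'$, and let $T_i$ be the $4M$-fold enlargements of the cubes. For $a\in B$, Lemmas 2 and 3 give
$$\sum_iG_H(a,T_i)G_H(x,T_i)\lesssim\frac{q}{\delta_3}\,\frac{g(\delta_2\rho)}{g(\delta_3\rho)}\lesssim q\,\frac{\delta_3^{\kappa}}{\delta_2^{1+\kappa}}.\tag{17}$$
This tends to zero with $\delta_3$.

Discard from $A$ every edge meeting a $T_i$. This can only decrease $D(0,x)$. By (2) and (17), the average of $D(\cdot,x)$ over $B$ remains at least $c_3q/2$.

For $a\in B$ and $z\in B'$ we have $G_H(a,z)\asymp g(\delta_2\rho)$. By (2) and (B),
$$D(a,z)\lesssim g(\delta_1\rho)\lesssim(\delta_2/\delta_1)\,g(\delta_2\rho).$$
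Fix $\delta_2$ small. Then (14) gives
$$\operatorname{avg}_{a\in B,\,z\in B'}\int f(a)\Gamma(a,z)\,d\nu_x\gtrsim g(\delta_2\rho)\,q.$$
Now fix $\delta_3$ small. By (16) and (17), this lower bound survives when we require $K$ to avoid all the $T_i$.

For such $K$, the network $H_s\setminus K$ is critical in every $T_i$. Applying (3) and (5) successively along the chain gives $\Gamma(a,0)\ge c(\delta_3)\operatorname{avg}_{z\in B'}\Gamma(a,z)$. Therefore
$$\operatorname{avg}_{a\in B}\int f(a)\Gamma(a,0)\,d\nu_x\ge c_4\,g(\rho)\,q.$$
Finally apply (15) with $U=B$, $z=0$, $b=x$ and $\gamma\asymp g(\rho)$. For small $\theta$ it yields $D(0,x)\ge c_2q$. ∎

*Proof of the Proposition.* Fix a small $\delta$, to be chosen in terms of $p$. Take $N\asymp\log L$ large scales $\rho_k$, with consecutive ratio $Q^4$, whose annuli lie inside $\Lambda_L$. Let $X_k=h_k\sum_{a\in S_{\rho_k}}\sigma_a$, with $h_k$ given by Lemma 4. We discard two kinds of cluster.

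*Thin clusters.* Call $K$ *thin* at scale $k$ if
$$\langle e^{X_k}\rangle_{\Lambda_L\setminus K}\ge\tfrac12\,\mu(e^{X_k}),$$
where the left side has free boundary conditions and omits the deleted spins.

For a set $\mathcal I$ of scales, add the field $X=\sum_{k\in\mathcal I}X_k$. Lemma 4, (6) and the Markov property give $\langle\sigma_o;\sigma_u\rangle_X\le2\delta^{|\mathcal I|}$. On the other hand, the current representation gives
$$\langle\sigma_o;\sigma_u\rangle_X=\sum_{K\not\ni*}W^{ou}(K)\left(\frac{\langle e^X\rangle_{H\setminus K}}{\langle e^X\rangle_H}\right)^2.$$
By Griffiths' inequalities, the numerator is at least $\prod_{k\in\mathcal I}\langle e^{X_k}\rangle_{\Lambda_L\setminus K}$. Successive applications of (C) bound the denominator by $C^{|\mathcal I|}\prod_{k\in\mathcal I}\mu(e^{X_k})$, with $C$ independent of $\delta$. The clusters that are thin at every scale of $\mathcal I$ therefore have weight at most $2(4C^2\delta)^{|\mathcal I|}$.

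If $K$ is not thin at scale $k$, we claim that, with $\rho=\rho_k$,
$$\sum_{a,b\in S_\rho}\big(G-G_{\Lambda_L\setminus K}\big)(a,b)\ge4c_1\rho^6g(\rho)\tag{18}$$
for some $c_1=c_1(\delta)>0$.

Couple the two FK measures monotonically. Let $x_i$ and $x_j'$ be the numbers of sites of $S_\rho$ in their respective clusters, multiplied by $h_k$. The two expectations of $e^{X_k}$ are $\mathbb E\prod\cosh x_i$ and $\mathbb E\prod\cosh x'_j$. The function $x^2/2-\log\cosh x$ is increasing and superadditive on $[0,\infty)$. Hence the logarithms of the two products differ by at most
$$\Delta=\tfrac12\Big(\sum x_i^2-\sum x_j'^2\Big)\ge0.$$
It follows that
$$\tfrac12\le\mathbb E\Big[\min(1,\Delta)\prod\cosh x_i\Big]\le\sqrt{\mu(e^{2X_k})\,\mathbb E\Delta}.$$
Since $\mu(e^{2X_k})\le e^{2\operatorname{Var}X_k}\le C_\delta$, this proves (18).

*Crowded clusters.* Call $K$ *crowded* at scale $k$ if more than a fraction $\epsilon_1$ of $S_{\rho_k}$ lies within distance $2\delta_1\rho_k$ of $K$. Choose $\epsilon_1\ll c_1$. By (1), pairs involving such a fraction of the points contribute at most half of the right side of (18).

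To estimate the weight of crowded clusters, sample independent spin configurations $\sigma,\sigma'$ on $H$. Open an edge with probability $1-e^{-4J_e}$ if both configurations agree across it. Given $\sigma\sigma'$, this is the FK model at doubled coupling on the edges where $\sigma\sigma'$ agrees, and the double current is the single current on the same graph. By the current–FK coupling [17, Theorem 3.2], the $W^{ou,\emptyset}$-weight of an increasing edge event is at most its probability in this percolation.

An open path has one of four types $(\sigma,\sigma')=(\pm,\pm)$. Consider crossings of an annulus by paths of one type. By FKG, their probability is largest when both boundaries are pinned to that type. Under this pinning, flip both spins on the cluster of the inner boundary. This identifies the probability of no crossing as $[(1-\lambda)/(1+\lambda)]^2$. Under any boundary spins, the total crossing probability is thus at most $16\lambda$.

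If $K$ comes within $2\delta_1\rho_k$ of a point of $S_{\rho_k}$, it crosses the annulus about that point out to distance $\rho_k$. By Lemma 2, this has conditional probability $O(\sqrt{\delta_1})$. Choose $\delta_1$ so that this probability is at most $\delta\epsilon_1$. Markov's inequality, applied in the disjoint annuli, bounds the weight of the clusters crowded at every scale of $\mathcal I$ by $\delta^{|\mathcal I|}$.

*Combining the scales.* The clusters that are thin at $N/4$ or more scales, or crowded at $N/4$ or more scales, have total weight at most $3\cdot2^N(C\delta)^{N/4}$. Choose $\delta$ so that this is at most $L^{-p}$.

Every remaining cluster has at least $N/2$ scales that are neither thin nor crowded. Fix a large $M_1$, depending on $c_1$. Select $n\ge c\log L$ of these scales, with consecutive ratios at least $2M_1^2$ and with $M_1\rho_k\le L$.

Starting at the largest selected scale and moving inward, remove the edges meeting $K\cap(\Lambda_{M_1\rho_k}\setminus\Lambda_{\rho_k/M_1})$. Before each removal the network is critical in $\Lambda_{M_1\rho_k}$. By (2), (B) and Lemma 2, changes outside this cube or inside $\Lambda_{\rho_k/M_1}$ affect correlations in $S_{\rho_k}$ by only $O(g(\rho_k)/M_1)$.

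For large $M_1$, inequality (18) and the absence of crowding therefore supply the hypothesis of Lemma 5. Each removal multiplies the magnetization at $0$ by at most $1-c_2$. Hence
$$G_{H\setminus K}(0,*)\le(1-c_2)^nG_H(0,*)\le L^{-\alpha}G_H(0,*),$$
for some $\alpha>0$. ∎

## 4 Discussion

### 4.1 The measured exponent

The Theorem shows that the coexistence curve of the lattice mixture cannot return to a parabola at any distance from the critical point, however narrow the asymptotic region may be. It does not distinguish $0.367$ from $0.326$, because the constants in the proof make $\varepsilon$ extremely small. It therefore does not explain the discrepancy reported in [1]. We also do not prove that the exponent exists; the bound holds whether or not it does.

### 4.2 Gravity, equilibration and wetting

The result concerns bulk equilibrium without gravity or walls. The auxiliary fields are removed in the course of the proof, so no experimental correction enters the bound. Applying it to a real liquid requires the usual assumption that the liquid belongs to the Ising universality class.

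### 4.3 Choice of order parameter

Suppose that the measured quantity, such as the refractive index, is a continuously differentiable function of composition and temperature. Suppose also that its composition derivative is nonzero at the consolute point. By the mean value theorem, its difference between the two phases is comparable to $\Delta\phi$, so it obeys the same bound.

## 5 Summary and conclusions

For the three-dimensional lattice mixture we have proved $\Delta\phi\ge c\,t^{1/2-\varepsilon}$, improving by a power the mean-field bound of [5]. Apart from established correlation inequalities, the proof rests on the recent critical estimates (A)–(C), which we have used as stated in [10]. Its main step is that deleting a random-current cluster lowers the magnetization at its tip by a power of the length scale, outside a set of clusters of arbitrarily small polynomial weight. A quantitative version strong enough to exclude $0.367$ remains open.
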